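\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\bbZ{\mathbb Z}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbC{\mathbb C}
\newcommand\bbF{\mathbb F}
\newcommand\bbH{\mathbb H}
\newcommand\bbA{\mathbb A}
\newcommand\cO{\mathcal O}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\fP{\mathfrak P}
\newcommand\fT{\mathfrak T}
\newcommand\eps{\varepsilon}
\newcommand\bsl{\backslash}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\tor{tor}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Nrd{Nrd}
\DeclareMathOperator\Nm{Nm}
\DeclareMathOperator\Hom{Hom}
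\DeclareMathOperator\End{End}
\DeclareMathOperator\Pic{Pic}

\begin{document}

\title[Torsion with constant coefficients]{Superpolynomial growth of torsion prime to the level in a congruence tower of closed hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a tower of principal congruence covers $M_n$ of a closed arithmetic hyperbolic $3$-manifold in which the torsion of $H_1(M_n;\bbZ)$ prime to the level has order at least $\exp(\kappa\vol(M_n)^{2/3})$, with $\kappa>0$. No spectral gap is needed. Instead, a quotient of Reidemeister torsions of acyclic unitary bundles is computed exactly in terms of flat line bundles over a torus of units.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma\subset\SL(2,\bbC)$ be a cocompact arithmetic lattice. Consider a decreasing sequence of torsion free congruence subgroups of $\Gamma$ with trivial intersection, and let $M_n$ be the corresponding hyperbolic $3$-manifolds. Bergeron and Venkatesh \cite[Conjecture 1.3]{BV} predict that
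\begin{equation}\label{conj}
\lim_{n\to\infty}\frac{\log|H_1(M_n;\bbZ)_{\tor}|}{\vol(M_n)}=\frac1{6\pi}.
\end{equation}
Much of the interest in this prediction comes from the relation between torsion classes and Galois representations, see \cite{CV,Sch}.

The analogue of \eqref{conj} is proved in \cite{BV} with $\bbZ$ replaced by a strongly acyclic module, that is, one whose Laplacians have a uniform spectral gap. For such modules, exponential growth has also been obtained on manifolds with cusps, see \cite{Pf,MR} and the recent refinements in \cite{Be}. With constant coefficients there is no gap, since the spectrum on $1$-forms of $\bbH^3$ reaches $0$. In this case L\^e \cite{Le} proved the upper bound predicted by \eqref{conj}. Liu \cite{Li} constructed towers with exponential growth, but his construction does not produce congruence subgroups. In a tower of $p$-power level, the homology modulo $p$ can be studied by Iwasawa theory \cite{CE}, which says nothing about other primes.

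This leaves a basic question. \emph{Is there a congruence tower of closed hyperbolic $3$-manifolds in which the torsion of $H_1(M_n;\bbZ)$ prime to the level grows faster than every polynomial in the volume?} To our knowledge no such tower was known. In this paper we give one.

Some notation is needed to describe it. Let $\omega=e^{2\pi i/3}$ and $F=\bbQ(\omega)$. The primes $\fp=(1-\omega)$ and $\fq=(\omega-2)$ of $F$ have norms $3$ and $7$, and $2$ is inert. Let $D$ be the quaternion algebra over $F$ ramified exactly at $2$ and $\fp$. Let $\cO\subset D$ be a maximal order, and let $\fT$ and $\fP$ be its two-sided primes above $2$ and $\fp$. The group $\cO^1$ of elements of reduced norm one is a cocompact lattice in $\SL(2,\bbC)$. For $n\ge1$ set
\[
\Gamma(n)=\{\gamma\in\cO^1\mid \gamma-1\in\fP^n\fT\fq\},\qquad M_n=\Gamma(n)\bsl\bbH^3 .
\]
These principal congruence subgroups are torsion free and have trivial intersection. For a prime number $\ell$, write $H_1(M_n;\bbZ)[\ell^\infty]$ for the $\ell$-primary torsion subgroup.

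\begin{theorem}\label{main}
There is a constant $\kappa>0$ such that for all sufficiently large $n$,
\[
\sum_{\ell\ \ge\ \kappa\vol(M_n)^{1/6}}\log\big|H_1(M_n;\bbZ)[\ell^\infty]\big|\ \ge\ \kappa\vol(M_n)^{2/3}.
\]
In particular, the torsion prime to the level grows superpolynomially, and infinitely many primes occur in it.
\end{theorem}

\begin{remark}
The theorem is unconditional, but it falls short of \eqref{conj}, which asks for the exponent $1$. The method only sees a family of closed geodesics of total length comparable to $\vol(M_n)^{2/3}$.
\end{remark}

\begin{remark}
The primes that we find are explicit. They divide the norms of the numbers $1+\omega\zeta\mu^{3^k}$, where $\zeta$ is a primitive fifth root of unity and $\mu>1$ is a root of $x^4-x^3-3x^2-x+1$.
\end{remark}

One step of the proof parallels a computation of M\"uller and Rochon \cite{MR}, although it does not use their theorems. They reduce the contribution of a cusp to flat line bundles over the torus defined by the units of a number field. The holonomies of these bundles are monomials in the conjugates of a unit, so their contribution to the torsion is explicit. It cancels in the alternating sum when the torus has dimension at least two, but this cancellation is not available for a circle. The equality of analytic and Reidemeister torsion then links such computations to integral homology.

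Our manifolds have no cusps, and we reach a circle of units by another route. We form a signed sum of sixteen flat unitary bundles whose character cancels on all closed geodesics except those coming from one quadratic extension $E/F$. The signed sum of the logarithms of their torsions is then a large multiple of a signed sum for line bundles over the circle of units of $E$. The small eigenvalues, over which we have no control, cancel along with everything else.

This cancellation is an instance of endoscopy for $\SL(2)$, due to Labesse and Langlands \cite{LL}. It is related to the isospectral manifolds of Vign\'eras \cite{Vi}. Bartel and Page \cite{BP} connect the differences between the homology groups of such manifolds with Hecke eigenvalues having a quadratic self-twist. Comparing orders of torsion groups through identities of analytic torsion goes back to Calegari and Venkatesh \cite{CV}. To avoid regulators we need our bundles to be acyclic. We deduce this from a single computation modulo $3$, in the spirit of the rational homology sphere towers of Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE}.

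We proceed as follows. The units and the bundles are described in \S\ref{s2}, and the bundles are shown to be acyclic in \S\ref{s3}. The sum over closed geodesics is evaluated in \S\ref{s4}. In \S\ref{s5} it is turned into a divisibility statement for $H_1(M_n;\bbZ)$, from which Theorem~\ref{main} is derived in \S\ref{s6}.

\section{The tower and its torus of units}\label{s2}

Let $\eps\in\bbC$ be the root of $x^2+\omega x+1$ with $|\eps|>1$. Set $E=F(\eps)$ and $\Pi=\eps-\eps^{-1}$. Then $\Pi^2=\omega^2-4$ generates $\fp\fq$. Hence $\cO_E=\cO_F[\eps]$, and $E/F$ is ramified exactly at $\fp$ and $\fq$. We have $\eps\equiv1$ at the prime above $\fp$ and $\eps\equiv-1$ at the prime above $\fq$. The polynomial is irreducible modulo $2$, so $2$ is inert in $E$ and $\eps$ has order $5$ in $\bbF_{16}^\times$.

Let $\eta=\prod_v\eta_v$ be the quadratic idele class character of $E/F$. It is trivial at infinity, and on the units at $\fp$ and at $\fq$ it is the Legendre symbol. With the bar denoting complex conjugation, put
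\[
\mu=\eps\bar\eps,\qquad \nu=\eps/\bar\eps .
\]

\begin{lemma}\label{units}
\begin{enumerate}
\item The units of $E$ of relative norm one are the $\pm\eps^m$, $m\in\bbZ$.
\item The element $\eps^{3^k}-1$ has valuation $1$ in $E_\fp$ for $k=0$, and $4k-1$ for $k\ge1$.
\item The conjugates of $\mu$ are $\mu^{\pm1},\nu^{\pm1}$. The units $\mu$ and $\nu$ are multiplicatively independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\eps|-|\eps|^{-1}\le1$, we have $|\eps|<2$. For (1) it therefore suffices to consider a unit $u$ of norm one with $1\le|u|\le\sqrt2$. Its trace $t=u+u^{-1}\in\cO_F$ satisfies $|\operatorname{Im}t|<\sqrt3/2$ and $|t|<3$, so $t\in\{0,\pm1,\pm2\}$. If $t=0$, then $E=F(\sqrt{-1})$, which is ramified at $2$. If $t=\pm1$, then $u\in F$ has norm $u^2\neq1$. Hence $u=\pm1$.

The norm of $\eps-1$ is $2+\omega$, which generates $\fp$, and $3$ has valuation $4$ in $E_\fp$. Expanding $(1+x)^3-1$ gives the successive valuations $1,3,7,11,\dots$, which is (2).

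Finally, the sum and the difference of $\mu+\mu^{-1}$ and $\nu+\nu^{-1}$ are $|\eps+\eps^{-1}|^2=1$ and $|\Pi|^2=\sqrt{21}$. So these two numbers are the conjugates $(1\pm\sqrt{21})/2$. Thus $\nu$ is conjugate to $\mu$ and is not a root of unity. As $|\nu|=1<\mu$, (3) follows.
\end{proof}

The field $E$ is split at neither $2$ nor $\fp$, so it embeds in $D$. Since $F$ has class number one, all maximal orders are conjugate, and we may assume $\cO_E\subset\cO$. For the facts on quaternion algebras used here and below, see \cite{Vo}. At a finite place $v\nmid2\fp$ we identify $D_v$ with $\End_{F_v}(E_v)$ in such a way that $\cO_v=\End(\cO_{E_v})$.

The element $\Pi$ is a uniformizer of $D_\fp$, and it acts by conjugation on $\cO/\fP=\bbF_9=\bbF_3(i)$ as the Frobenius automorphism. Let
\[
U_n=\cO_\fp^1\cap(1+\Pi^n\cO_\fp),\qquad \Gamma_n=\cO^1\cap U_n,\qquad X_n=\Gamma_n\bsl\bbH^3\qquad(n\ge1).
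\]
The quotient $U_n/U_{n+1}$ has order $3$ for even $n$. For odd $n$ it is identified with $\bbF_9$ by $1+y\Pi^n\mapsto y$. The group $U_1$ is pro-$3$, and the only elements of order $3$ in $D^\times$ are the scalars $\omega^{\pm1}\notin\cO^1$. Hence $\Gamma_n$ is torsion free and $X_n$ is a closed oriented manifold.

Let $C_5\subset\bbF_{16}^\times$ be the image of $\cO_2^1$. By strong approximation,
\begin{equation}\label{quot}
\Gamma_n/\Gamma(n+1)\cong U_n/U_{n+1}\times C_5\times\SL(2,\bbF_7),\qquad \vol(M_n)\asymp[U_1:U_n]\asymp3^{3n/2}.
\end{equation}
The group $\PSL(2,\bbF_7)$ has two irreducible representations $\sigma,\bar\sigma$ of dimension $3$. Their characters take the values $-1,0,1$ on elements of order $2,3,4$, and $(-1\pm\sqrt{-7})/2$ on the two classes of order $7$. We call a representation of $\Gamma_n$ \emph{admissible} if, in terms of \eqref{quot}, it is the tensor product of a character of $U_n/U_{n+1}$, a nontrivial character of $C_5$, and one of $\sigma,\bar\sigma$. Admissible representations are unitary, and their duals are admissible.

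Now fix $k\ge1$ and put
\[
N=3^k,\qquad n=4k-1.
\]
By Lemma~\ref{units}, $\eps^m\in\Gamma_n$ if and only if $N\mid m$. Choose a nontrivial character $\chi$ of $C_5$, and let $\zeta=\chi(\eps^N)$, a primitive fifth root of unity. Define virtual characters of $U_n$, $\cO_2^1$ and $\cO_\fq^1$ by
\[
\Theta_\fp(1+y\Pi^n)=3\big(\mathbf 1_{\bbF_3}(y)-\mathbf 1_{i\bbF_3}(y)\big),\qquad
\Theta_2=\chi-\bar\chi,\qquad \Theta_\fq=\tr\sigma-\tr\bar\sigma .
\]
The first is the difference of the permutation characters of $\bbF_9/\bbF_3$ and $\bbF_9/i\bbF_3$, so it is a signed sum of four characters. The third is supported on the elements whose reduction is conjugate to $\pm\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$ with $y\ne0$. There it equals $\left(\frac y7\right)\sqrt{-7}$, for a suitable choice of the square root.

At the other finite places let $\Theta_v=1$ on $\cO_v^1$. Extend every $\Theta_v$ by zero to $D_v^1$, and let $\Theta=\prod_v\Theta_v$. On $\Gamma_n$ this is a signed sum of the characters of sixteen admissible representations.

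\begin{lemma}\label{equiv}
We have $\Theta_v(x^{-1}gx)=\eta_v(\Nrd x)\Theta_v(g)$ for all $x\in\cO_v^\times$. For $v=2$ this holds for all $x\in D_2^\times$.
\end{lemma}

\begin{proof}
At $\fp$, a unit with residue $x\in\bbF_9^\times$ sends $y$ to $x^2y$, and $\eta_\fp$ of its reduced norm is $x^4=\pm1$. The claim follows because $\Theta_\fp=3y^2$ when $y^4=1$, and $\Theta_\fp=0$ otherwise. At $\fq$, conjugation by $x$ multiplies the parameter $y$ by $\det x$ modulo squares. At $2$, units act trivially on $C_5$ and a uniformizer acts by inversion, while $\eta_2$ is unramified and nontrivial. At the other places $\eta_v$ is unramified.
\end{proof}

\section{Acyclicity of the flat bundles}\label{s3}

We first prove a vanishing result for the Bianchi group, where generators are available, and then transfer it to $D$. Let $\Delta\subset\SL(2,\cO_F)$ be the group of matrices that are upper triangular unipotent modulo $\fp$. It contains
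\[
a=\begin{pmatrix}\omega&1\\0&\omega^2\end{pmatrix},\qquad
b=\begin{pmatrix}\omega&0\\1-\omega&\omega^2\end{pmatrix},\qquad
c=\begin{pmatrix}\omega&0\\0&\omega^2\end{pmatrix},
\]
and one checks that
\begin{equation}\label{rel}
a^3=b^3=c^3=1,\qquad ba=acb,\qquad \tr(ab)=-\omega,\qquad\tr(ab^{-1})=1+\omega .
\end{equation}

\begin{lemma}\label{gen}
The group $\Delta$ is generated by $a$ and $b$.
\end{lemma}

\begin{proof}
The subgroup $\langle a,b\rangle$ contains $c$. The conjugates of $ac^{-1}$ and $bc^{-1}$ by powers of $c$ generate all elementary matrices lying in $\Delta$. Let $(x,y)$ be the first column of an element of $\Delta$, with $y\ne0$. Every complex number is within $1/\sqrt3$ of $\cO_F$. Subtracting a multiple of $y$ from $x$, we arrange that $0<|x|\le|y|/\sqrt3$. Subtracting an element of $x\fp$ from $y$, we then replace $y$ by a number of modulus at most $|x|$. By induction we reach $y=0$, and then $x$ is a power of $\omega$.
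\end{proof}

The group $\SL(2,\bbF_4)\cong A_5$ has two irreducible representations $\tau,\tau'$ of dimension $3$. Their characters vanish on elements of order $3$ and take the values $(1\pm\sqrt5)/2$ on the two classes of order $5$. We regard $\sigma,\bar\sigma,\tau,\tau'$ as representations of $\SL(2,\cO_F)$ by reduction modulo $\fq$ and $2$. Let $\Delta(r)$ be the principal congruence subgroup of level $\fp^r$.

\begin{proposition}\label{bianchi}
If $V$ is the tensor product of one of $\sigma,\bar\sigma$ with one of $\tau,\tau'$, then $H^1(\Delta(r);V)=0$ for all $r\ge1$.
\end{proposition}

\begin{proof}
The four representations $V$ are Galois conjugate, so it suffices to treat one. Reduce invariant lattices modulo a prime above $3$, keep the names $\sigma,\tau$ for the reductions over $\overline{\bbF}_3$, and let $W=\Hom(\sigma,\tau)$. We will show that
\begin{equation}\label{mod3}
H^1(\Delta;W)=0.
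\end{equation}
This suffices. Indeed, $\Delta/\Delta(r)$ is a $3$-group, so the module coinduced from the restriction of $W$ to $\Delta(r)$ has a filtration with all quotients $W$. Shapiro's lemma gives $H^1(\Delta(r);W)=0$, and Nakayama's lemma gives the vanishing in characteristic zero.

\emph{Step 1: matrices for $a$ and $b$.} In either representation let $T_1,T_2,T_3,T_4$ be the traces of $ab$, $a^{-1}b^{-1}$, $ab^{-1}$, $a^{-1}b$. By \eqref{rel}, the images of $ab$ and $ab^{-1}$ in $\PSL(2,\bbF_7)$ have orders $7$ and $4$. Their images in $\SL(2,\bbF_4)$ lie in the two different classes of order $5$. Since $-7\equiv5\equiv i^2$ modulo $3$, we may choose $\sigma$ and $\tau$ within their pairs so that $(T_1,\dots,T_4)$ equals
\[
(1-i,\ 1+i,\ 1,\ 1)\ \text{ for }\sigma,\qquad(-1-i,\ -1-i,\ -1+i,\ -1+i)\ \text{ for }\tau .
\]
In characteristic $3$ we have $(a-1)^2=1+a+a^{-1}$, and likewise for $b$. So in both cases
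\[
\tr\big((a-1)^2(b-1)^2\big)=T_1+T_2+T_3+T_4\neq0.
\]
Hence $a$ and $b$ act as regular unipotent matrices whose invariant flags are opposite. In a suitable basis,
\[
a=\begin{pmatrix}1&1&\alpha\\0&1&1\\0&0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0&0\\x&1&0\\z&y&1\end{pmatrix}.
\]
Computing the four traces gives
\[
xy=T_1+T_2+T_3+T_4,\qquad z=T_1+T_4,\qquad \alpha xy=T_1+T_3,\qquad x+y=T_1-\alpha z .
\]
The unique solution is $\alpha=z=-1-i$, $x=y=-1$ for $\sigma$, and $\alpha=-1$, $z=1$, $x=y=i$ for $\tau$. From $c=a^{-1}bab^{-1}$ we obtain
\[
\sigma(c)=\begin{pmatrix}-1+i&-1+i&1-i\\1-i&1&-1-i\\1-i&1+i&-i\end{pmatrix},\qquad
\tau(c)=\begin{pmatrix}-1&-1&1\\-i&1-i&1+i\\-1&-1+i&i\end{pmatrix}.
\]
The $(1,1)$ entry of $(\sigma(c)-1)^2$ is $-i$, so $\sigma(c)$ is also regular unipotent. Consequently $W$ and $W^*$ are free modules over each of $\langle a\rangle,\langle b\rangle,\langle c\rangle$, and the invariants of each of these groups have dimension $3$.

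\emph{Step 2: reduction to a rank computation.} By freeness, every class in $H^1(\Delta;W)$ is represented by a cocycle $\varphi$ with $\varphi(a)=0$ and $\varphi(b)=(b-1)w$ for some $w\in W$. The relation $ba=acb$ gives $\varphi(c)=(a^{-1}-c)\varphi(b)$. Put $\Sigma=1+c+c^2$. Since $\Sigma\varphi(c)=0$, the vector $w$ lies in the kernel of
\[
\Phi=\Sigma(1-a^{-1})(1-b)=\Sigma(1-b)(1-a^{-1}),
\]
where the second equality uses $a^{-1}b=cba^{-1}$. The two expressions show that $\ker\Phi\supset W^a+W^b$.

The element $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)\in\Delta$ acts trivially in $\tau$, and its eigenvalues in $\sigma$ are primitive seventh roots of unity. So $W^a\cap W^b=W^\Delta=0$ by Lemma~\ref{gen}, and $W^a+W^b$ has dimension $6$. If $\Phi$ has rank $3$, it follows that $w=w_a+w_b$ with $w_a\in W^a$ and $w_b\in W^b$. Then $\varphi$ is the coboundary of $w_a$.

The transpose of $\Phi$ is $(1-a)(1-b^{-1})\Sigma$, acting on $W^*=\Hom(\tau,\sigma)$. It therefore remains to show that $(1-a)(1-b^{-1})$ is injective on $(W^*)^c$.

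\emph{Step 3: the computation.} The following matrices $Z$ satisfy $\sigma(c)Z=Z\tau(c)$ and form a basis of $(W^*)^c$:
\[
\begin{pmatrix}1+i&i&i\\1-i&-1+i&1-i\\-i&-1+i&1-i\end{pmatrix},\quad
\begin{pmatrix}-1&-1+i&-1+i\\1+i&i&-1+i\\i&1+i&1+i\end{pmatrix},\quad
\begin{pmatrix}1&-1-i&i\\0&0&0\\-i&-1+i&1\end{pmatrix}.
\]
For $Y=(1-b^{-1})Z=Z-\sigma(b)^{-1}Z\tau(b)$, the entries $(Y_{21},Y_{31},Y_{32})$ are respectively
\[
(0,\ 1+i,\ -1-i),\qquad(-1-i,\ 1-i,\ i),\qquad(1,\ -1-i,\ 0).
\]
These three vectors have determinant $-i\ne0$. On the other hand, a matrix fixed by $a$ intertwines the two upper triangular regular unipotent matrices $\tau(a)$ and $\sigma(a)$, so it is upper triangular. This proves the injectivity, and with it \eqref{mod3}.
\end{proof}

\begin{theorem}\label{acyclic}
For every $n\ge1$ and every admissible $\rho$, we have $H^*(X_n;\rho)=0$.
\end{theorem}

\begin{proof}
Since $\rho$ has no invariants and its dual is admissible, by Poincar\'e duality it suffices to treat $H^1$. Suppose that $H^1(X_n;\rho)\ne0$. By Matsushima's formula and strong approximation, there is an automorphic representation of $D^1(\bbA)$ whose archimedean component has nonzero cohomology in degree one and whose finite part contains $\rho^*$. It occurs in the restriction of an automorphic representation $\pi'$ of $D^\times(\bbA)$, see \cite{LL,HS}, and $\pi'$ is not one-dimensional. The Jacquet--Langlands correspondence \cite{JL} gives a cuspidal representation $\pi$ of $\GL(2,\bbA)$ with $\pi_v=\pi'_v$ for $v\nmid2\fp$.

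The representation $\pi'_2$ contains a nontrivial character of $C_5$. So it has dimension greater than one, and it is trivial on the normal subgroup $D_2^1\cap(1+\fT\cO_2)$. The group $1+\fT\cO_2$ then acts through a character of the reduced norm, so a twist of $\pi_2'$ has level zero. By \cite[\S56]{BH}, $\pi_2$ is a twist of a supercuspidal representation of level zero. The latter contains a cuspidal representation of $\GL(2,\bbF_4)$, which has dimension $3$. Hence $\pi_2$ contains $\tau$ or $\tau'$.

For $r$ large, let $U'\subset\SL(2,\widehat\cO_F)$ be the principal congruence subgroup of level $\fp^r$. Consider the forms in $\pi$ on which $U'$ acts through a sum of copies of the four representations $V$ of Proposition~\ref{bianchi}. We have just shown that this space is nonzero, and it is stable under $\GL(2,\bbC)\times\GL(2,\widehat\cO_F)$. Now
\[
\GL(2,\bbA)=\GL(2,F)\cdot\bbC^\times\SL(2,\bbC)\cdot\GL(2,\widehat\cO_F),
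\]
so these forms do not all vanish on $\SL(2,\bbC)$. Their restrictions give a nonzero cuspidal class for $\Delta(r)$ in degree one, with coefficients in one of the $V$. Cuspidal cohomology injects into cohomology \cite{Bo}, which contradicts Proposition~\ref{bianchi}.
\end{proof}

\section{Reduction to the torus of units}\label{s4}

We return to $n=4k-1$ and $N=3^k$. For $1\ne\gamma\in\Gamma_n$, let $l(\gamma)$ be the length of the corresponding closed geodesic of $X_n$, and let $l_0(\gamma)$ be its primitive length. Consider
\[
S(\gamma)=\sum_{[\gamma']}l_0(\gamma')\,\Theta(\gamma'),
\]
where the sum is over the conjugacy classes of $\Gamma_n$ having the same trace as $\gamma$.

To factor this sum, let $I_n$ be the index of $\Gamma_n$ in $\widetilde\Gamma=\cO^\times/\cO_F^\times$, in which it embeds as a normal subgroup. Let $L=F(\gamma)$, and for $x\in D_v^\times$ let $B_x=L_v\cap x\cO_vx^{-1}$. When $L\cong E$, set
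\[
O_v(\gamma)=\sum_{x\in L_v^\times\bsl D_v^\times/\cO_v^\times}[\cO_{L_v}^\times:B_x^\times]\ \eta_v(\Nrd x)\,\Theta_v(x^{-1}\gamma x).
\]

\begin{lemma}\label{global}
If $L\not\cong E$, then $S(\gamma)=0$. If $L\cong E$, then
\[
S(\gamma)=C\,l(\eps)\,I_n\prod_{v<\infty}O_v(\gamma),
\]
where $C$ is a positive rational number independent of $k$ and $\gamma$.
\end{lemma}

\begin{proof}
Since $\eta$ is trivial on $F^\times$, Lemma~\ref{equiv} shows that $\Theta$ is invariant under conjugation by $\widetilde\Gamma$. By the Skolem--Noether theorem, the $\widetilde\Gamma$-classes with the trace of $\gamma$ are those of the elements $\gamma'=x^{-1}\gamma x$ that lie in $\Gamma_n$, with $x\in L^\times\bsl D^\times/\cO^\times$.

Let $B_x=L\cap x\cO x^{-1}$. The centralizer of $\gamma'$ in $\widetilde\Gamma$ is $Z\cong B_x^\times/\cO_F^\times$, and the $\widetilde\Gamma$-class of $\gamma'$ splits into $I_n/[Z:Z\cap\Gamma_n]$ classes of $\Gamma_n$. The group $\cO_L^\times/\cO_F^\times$ has rank one. For an element $g$ of infinite order in it, the number
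\[
r_L=l(g)/[\cO_L^\times/\cO_F^\times:\langle g\rangle]
\]
does not depend on $g$. Taking for $g$ a generator of $Z\cap\Gamma_n$, we find
\[
S(\gamma)=I_n\,r_L\sum_{x\in L^\times\bsl D^\times/\cO^\times}[\cO_L^\times:B_x^\times]\,\Theta(x^{-1}\gamma x).
\]

Write hats for finite ideles. Strong approximation and class number one give $D^\times/\cO^\times=\widehat D^\times/\widehat\cO^\times$. By Lemma~\ref{equiv}, the function $x\mapsto\eta(\Nrd x)\Theta(x^{-1}\gamma x)$ is well defined on the right hand side, and on $D^\times$ it equals $\Theta(x^{-1}\gamma x)$. So the sum may be taken over $L^\times\bsl\widehat D^\times/\widehat\cO^\times$.

Left translation by $t\in\widehat L^\times$ permutes this set, preserves $B_x$, and multiplies the summand by $\eta(\Nm_{L/F}t)$. The sum therefore vanishes unless $\eta\circ\Nm_{L/F}=1$. By class field theory, this condition means that $L\cong E$.

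In that case the summand is constant on each $\widehat L^\times$-orbit, and the orbit of $x$ consists of $|\Pic B_x|$ double cosets. The class number formula for orders reads
\[
|\Pic B_x|\,[\cO_L^\times:B_x^\times]=|\Pic\cO_L|\,[\widehat\cO_L^\times:\widehat B_x^\times].
\]
The sum now factors as claimed, with $C=|\Pic\cO_E|\,r_E/l(\eps)\in\bbQ$.
\end{proof}

If $L\cong E$, then by Lemma~\ref{units} and the congruence $\gamma\equiv1$ modulo $\fP$, the element $\gamma$ has the trace of $\eps^{Nj}$ for a unique $j\ge1$. So we may take $\gamma=\eps^{Nj}$. Put
\[
f=\frac{\gamma-\gamma^{-1}}{\Pi}\in\cO_F,\qquad w_v=\eta_v(f)\,|f|_v^{-1}.
\]
The order $\cO_F[\gamma]$ has conductor $(f)$ in $\cO_E$.

\begin{lemma}\label{local}
For $v\nmid2\fp\fq$ we have $O_v(\gamma)=w_v$. Moreover, with signs independent of $j$,
\[
O_\fq(\gamma)=\pm\sqrt{-7}\,(-1)^jw_\fq,\qquad O_2(\gamma)=2(\zeta^j-\zeta^{-j})\,w_2,\qquad
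O_\fp(\gamma)=\pm\frac9{N^2}\Big(\frac j3\Big)w_\fp .
\]
\end{lemma}

\begin{proof}
Suppose first that $v\nmid2\fp$. Let $\varpi$ be a uniformizer of $F_v$, let $q$ be the order of the residue field, and let $d=v(f)$. The double cosets correspond to lattices in $E_v$ up to multiplication by $E_v^\times$. They are represented by the orders $B_r=\cO_{F_v}+\varpi^r\cO_{E_v}$, $r\ge0$, and $B_r=x_r\cO_{E_v}$ with $\det x_r=\varpi^r$. We have $x_r^{-1}\gamma x_r\in\cO_v$ exactly when $r\le d$.

If $v\neq\fq$, put $e=\eta_v(\varpi)=\pm1$. For $r\ge1$ the index $[\cO_{E_v}^\times:B_r^\times]$ is $q^{r-1}(q-e)$. Hence
\[
O_v(\gamma)=1+\sum_{r=1}^de^rq^{r-1}(q-e)=(eq)^d=w_v .
\]

If $v=\fq$, the index is $7^r$. Write $\gamma=s+\frac f2\Pi$, so that $s\equiv(-1)^j$ modulo $\fq$. In the basis $(1,\varpi^r\Pi)$ of $B_r$, the matrix of $\gamma$ is
\[
\begin{pmatrix}s&\tfrac12f\,\Pi^2\varpi^r\\[2pt] \tfrac12f\varpi^{-r}&s\end{pmatrix}.
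\]
It is scalar modulo $\fq$ for $r<d$, so only $r=d$ contributes. For $r=d$ it reduces to $s\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$ with $y=sf\varpi^{-d}/2$. Modulo $7$, the number $2$ is a square and $-1$ is not. Therefore
\[
O_\fq(\gamma)=\pm\sqrt{-7}\,(-1)^j\,\eta_\fq(f\varpi^{-d})\,\eta_\fq(\varpi^d)\,7^d,
\]
as claimed.

At $2$ there are two double cosets, each of index one. By Lemma~\ref{equiv} each contributes $\Theta_2(\gamma)=\zeta^j-\zeta^{-j}$. When this is nonzero, $f$ is a unit at $2$ and $w_2=1$.

At $\fp$ there is a single double coset, of index one. By Lemma~\ref{units}, $\eps^N=1+y\Pi^n$ with $y$ a unit of $E_\fp$, whose residue lies in $\bbF_3^\times$. So $O_\fp(\gamma)=\Theta_\fp(\gamma)$ equals $3$ if $3\nmid j$ and $0$ otherwise. If $3\nmid j$, then $f$ has valuation $(n-1)/2=2k-1$ in $F_\fp$, and its ratio to the value of $f$ at $j=1$ is congruent to $j$ modulo $\fp$. Hence $w_\fp=\pm\big(\frac j3\big)N^2/3$.
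\end{proof}

\begin{proposition}\label{sum}
There is a positive rational number $A$, independent of $k$, such that
\[
S(\eps^{Nj})=\pm AN^4\,l(\eps)\,(-1)^j(\omega^j-\omega^{-j})(\zeta^j-\zeta^{-j})\big(\mu^{Nj}+\mu^{-Nj}-\nu^{Nj}-\nu^{-Nj}\big)
\]
for all $j\geq1$, with a sign depending only on $k$. For all other traces, $S$ vanishes.
\end{proposition}

\begin{proof}
The product formulas for $\eta$ and for the absolute value give
\[
\prod_vw_v=|f|^2=\frac{|\eps^{Nj}-\eps^{-Nj}|^2}{\sqrt{21}}=\frac{\mu^{Nj}+\mu^{-Nj}-\nu^{Nj}-\nu^{-Nj}}{\sqrt{21}} .
\]
Next, $\big(\frac j3\big)=(\omega^j-\omega^{-j})/\sqrt{-3}$, and $\sqrt{-7}/(\sqrt{-3}\sqrt{21})=\pm1/3$. Finally,
\[
I_n=I_1[U_1:U_{4k-1}]=I_1\,27^{2k-1}=I_1N^6/27 .
\]
The result follows from Lemmas~\ref{global} and \ref{local}.
\end{proof}

\section{Reidemeister torsion and integral homology}\label{s5}

For a unitary representation $\rho$ of $\Gamma_n$, the Ruelle zeta function is defined for $\operatorname{Re}s>2$ by
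\[
\log R(s,\rho)=-\sum_{[\gamma]\ne1}\frac{l_0(\gamma)}{l(\gamma)}\,\tr\rho(\gamma)\,e^{-sl(\gamma)} .
\]
It is real for real $s$, as one sees by replacing $\gamma$ with $\gamma^{-1}$. By a theorem of Fried \cite{Fr}, it extends meromorphically to $\bbC$. If $\rho$ is acyclic, it is regular at $0$ and its value there is the square of the analytic torsion, up to sign and inversion. By the Cheeger--M\"uller theorem \cite{Ch,Mu}, this says that
\begin{equation}\label{fried}
R(0,\rho)=\pm\big(t(\rho)\,\overline{t(\rho)}\big)^{\pm1}.
\end{equation}
Here $t(\rho)$ is the determinant of the based acyclic complex of cellular chains of $X_n$ with coefficients in $\rho$. When $\rho$ has finite image, $t(\rho)$ is well defined up to roots of unity.

Let $K\subset\bbC$ be a finite Galois extension of $\bbQ$ containing $\eps$ and the $420$th roots of unity. All admissible representations are defined over $K$, so their torsions lie in $K^\times$. For a prime $\lambda$ of $K$, let $v_\lambda$ be the normalized valuation. Put
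\[
h_k=|H_1(M_{4k};\bbZ)_{\tor}| .
\]

\begin{lemma}\label{length}
If $\rho$ is admissible and $\lambda\nmid210$, then $|v_\lambda(R(0,\rho))|\le6\,v_\lambda(h_k)$.
\end{lemma}

\begin{proof}
Let $G=\Gamma_n/\Gamma(4k)$. By \eqref{quot} its order is a unit at $\lambda$. Let $\Lambda$ be a $G$-stable lattice in $\rho$ over the localization of $\cO_K$ at $\lambda$. It has rank $3$, and
\[
H_q(X_n;\Lambda)=\big(H_q(M_{4k};\bbZ)\otimes\Lambda\big)_G
\]
is a direct summand of $H_q(M_{4k};\bbZ)\otimes\Lambda$. It is finite by Theorem~\ref{acyclic}, so it lies in the torsion submodule. It therefore vanishes for $q\ne1$, and for $q=1$ it has length at most $3v_\lambda(h_k)$.

Up to sign, $v_\lambda(t(\rho))$ is the alternating sum of these lengths. The same bound applies to $\overline{t(\rho)}=t(\bar\rho)$, and we conclude by \eqref{fried}.
\end{proof}

Let $\Xi$ be the set of the four numbers $\xi=-\omega^u\zeta^{u'}$ with $u,u'=\pm1$, and put $e(\xi)=uu'$. These are primitive $30$th roots of unity, and $e(\xi^{-1})=e(\xi)$. Define
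\begin{equation}\label{Q}
Q_k=\prod_{\xi\in\Xi}\left(\frac{(1-\xi\mu^N)(1-\xi\mu^{-N})}{(1-\xi\nu^N)(1-\xi\nu^{-N})}\right)^{e(\xi)}\in K^\times .
\end{equation}
No factor vanishes, by Lemma~\ref{units}. Each factor is the torsion of a flat line bundle over the circle of units, whose holonomy is $\xi$ times a monomial $\eps^{\pm N}\bar\eps^{\,\pm N}$.

\begin{theorem}\label{divis}
For every $k\ge1$ and every prime $\lambda\nmid210$ of $K$,
\[
v_\lambda(h_k)\ \ge\ \frac{A}{96}\,N^3\,|v_\lambda(Q_k)| .
\]
\end{theorem}

\begin{proof}
Write $\Theta=\sum\pm\tr\rho$, with sixteen admissible $\rho$, and let $R(s,\Theta)=\prod R(s,\rho)^{\pm1}$. Group the conjugacy classes according to their trace. Since
\[
(-1)^j(\omega^j-\omega^{-j})(\zeta^j-\zeta^{-j})=\sum_{\xi\in\Xi}e(\xi)\,\xi^j,
\]
Proposition~\ref{sum} gives, for $\operatorname{Re}s>2$ and $z=e^{-sNl(\eps)}$,
\begin{align*}
\log R(s,\Theta)&=-\sum_{j\ge1}\frac{S(\eps^{Nj})}{Nj\,l(\eps)}\,z^j\\
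&=\pm AN^3\sum_{\xi\in\Xi}e(\xi)\log\frac{(1-\xi\mu^Nz)(1-\xi\mu^{-N}z)}{(1-\xi\nu^Nz)(1-\xi\nu^{-N}z)} .
\end{align*}
Multiply by a denominator $m$ of $A$ and exponentiate. The resulting identity of meromorphic functions can be evaluated at $s=0$, where it reads
\[
R(0,\Theta)^m=Q_k^{\pm mAN^3}.
\]
We now take valuations and apply Lemma~\ref{length} to each of the sixteen factors.
\end{proof}

\section{Growth of torsion in homology}\label{s6}

It remains to show that the numerator and the denominator in \eqref{Q} do not cancel. We use the following facts, in which $m\to\infty$.
\begin{enumerate}
\item[(a)] If $\alpha$ is algebraic, has modulus one and is not a root of unity, then $\log|\alpha^m-1|=o(m)$. This is due to Gelfond \cite{Ge}.
\item[(b)] If $\alpha,\alpha'$ are multiplicatively independent units of a number field, then the ideal $(\alpha^m-1,\alpha'^m-1)$ has norm $e^{o(m)}$. This is a case of the theorem of Corvaja and Zannier \cite{CZ}.
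\item[(c)] If $\alpha$ is a unit that is not a root of unity and $\lambda$ is fixed, then $v_\lambda(\alpha^m-1)=O(\log m)$. This follows from the $\lambda$-adic logarithm.
\end{enumerate}
Let $\xi_0=-\omega\zeta$ and $\beta_k=1-\xi_0\mu^N$. Let $\mathcal P_k$ be the set of primes $\lambda\nmid210$ of $K$ that divide $\beta_k$.

\begin{proposition}\label{height}
As $k\to\infty$,
\[
\sum_{\lambda\in\mathcal P_k}|v_\lambda(Q_k)|\log\Nm\lambda\ \ge\ 2N\log\mu-o(N).
\]
Moreover, the residue characteristic $\ell$ of any $\lambda\in\mathcal P_k$ satisfies $\ell+1\ge3N/[K:\bbQ]$.
\end{proposition}

\begin{proof}
Let $\lambda\in\mathcal P_k$. The $30$th roots of unity are distinct modulo $\lambda$. So among the factors of \eqref{Q} involving $\mu$, exactly two are divisible by $\lambda$, namely $1-\xi_0\mu^N$ and $1-\xi_0^{-1}\mu^{-N}$. Both have exponent $1$ and valuation $v_\lambda(\beta_k)$.

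In the same way, among the factors involving $\nu$, either none is divisible by $\lambda$ or exactly two are. In the second case they have the same exponent and the same valuation, which is at most $v_\lambda(\nu^{30N}-1)$. Since $\beta_k$ divides $\mu^{30N}-1$, in both cases
\[
|v_\lambda(Q_k)|\ \ge\ 2v_\lambda(\beta_k)-2\min\big\{v_\lambda(\mu^{30N}-1),\,v_\lambda(\nu^{30N}-1)\big\}.
\]
Multiply by $\log\Nm\lambda$ and sum over $\mathcal P_k$. By (b) and Lemma~\ref{units}, the terms with the minimum contribute $o(N)$. By (c), the primes dividing $210$ contribute $O(\log N)$ to $\log|\Nm\beta_k|$. Hence the sum in the statement is at least $2\log|\Nm\beta_k|-o(N)$.

To estimate the norm, consider $\log|\iota(\beta_k)|$ for each embedding $\iota$ of $K$. It equals $N\log\mu+O(1)$ if $\iota(\mu)=\mu$, and $O(1)$ if $\iota(\mu)=\mu^{-1}$. If $\iota(\mu)=\nu^{\pm1}$, then
\[
|\iota(\beta_k)|\ge\tfrac1{30}|\nu^{30N}-1|=e^{o(N)}
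\]
by (a). Thus $\log|\Nm\beta_k|\ge N\log\mu-o(N)$, which proves the first assertion.

For the second, $\mu^N$ has order $30$ modulo $\lambda$, so the order of $\mu$ is divisible by $3N$. If $d\le[K:\bbQ]$ is the residue degree of $\lambda$, then $3N$ divides $\ell^{2d}-1$. This number has the same $3$-adic valuation as $d(\ell^2-1)$. As one of $\ell\pm1$ is prime to $3$, we get $d(\ell+1)\ge3N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For every prime number $\ell$ we have
\[
[K:\bbQ]\,\log\big|H_1(M_{4k};\bbZ)[\ell^\infty]\big|=\sum_{\lambda\mid\ell}v_\lambda(h_k)\log\Nm\lambda .
\]
By Theorem~\ref{divis} and Proposition~\ref{height}, there is $\kappa_0>0$ such that for all large $k$,
\begin{equation}\label{final}
\sum_{\ell\ge\kappa_0N}\log\big|H_1(M_{4k};\bbZ)[\ell^\infty]\big|\ \ge\ \kappa_0N^4 .
\end{equation}
By \eqref{quot}, $\vol(M_{4k})\asymp3^{6k}=N^6$. This proves the theorem when the index is a multiple of $4$.

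Now let $4k\le n<4k+4$. The covering $M_n\to M_{4k}$ has bounded degree, which is a power of $3$. By the transfer, $H_1(M_{4k};\bbZ)[\ell^\infty]$ is a direct summand of $H_1(M_n;\bbZ)[\ell^\infty]$ for every $\ell\ne3$. So \eqref{final} holds for $M_n$ as well, and $\vol(M_n)\asymp N^6$.
\end{proof}

\end{document}
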